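\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aff}{Aff}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{M_{0,5}}
\newcommand{\Mb}{\overline{M}_{0,5}}
\newcommand{\g}{\mathbf{g}}

\title{Linearity of Automorphism Groups of Some Cocompact Fuchsian Groups and of Extensions of Veech Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

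\begin{abstract}
Let $G_k=\langle a,b\mid [a,b]^k\rangle$, $k\geq 2$, be the cocompact Fuchsian group which uniformizes a torus with one cone point. We prove that $\Aut(G_k)$ is linear over $\Z$. It follows that in every genus $g\geq 2$ there are lattice Veech groups whose extension by the closed surface group is linear. We also give a cyclic cover of a compact complex hyperbolic surface, branched along a smooth totally geodesic curve, whose fundamental group is linear. These results come from an integrality criterion, in the style of Deligne and Mostow, under which a double hypergeometric integral defines a discrete and faithful representation in $\mathrm{PU}(4,2)$ of an orbifold fundamental group.
\end{abstract}

\section{Introduction}

Let $\Lambda$ be a finitely generated Fuchsian group. It is a long-standing problem to decide when $\Aut(\Lambda)$ is linear. If $\Lambda$ is free, the answer is known. The group $\Aut(F_2)$ is linear by \cite{DFG} and Krammer's theorem on the braid group $B_4$ \cite{Kr1}, while $\Aut(F_n)$ is not linear for $n\geq 3$ \cite{FP}; see \cite{Ha} for a recent strengthening. If $\Lambda=\pi_1(\Sigma_g)$ is a closed surface group, then $\Aut(\Lambda)$ is the extended mapping class group of $\Sigma_g$ with one marked point, and the problem is open for all $g\geq 2$. To our knowledge, it was open for every cocompact $\Lambda$ with infinite outer automorphism group. The linearity of braid groups \cite{Bi,Kr2} does not answer it. Indeed, when $\Lambda$ has genus zero, $\Aut(\Lambda)$ is virtually the quotient of the mapping class group of a punctured sphere by some powers of Dehn twists, and linearity does not pass to quotients.

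Let us recall two related questions. The first concerns surface bundles. A subgroup of $\Out(\pi_1(\Sigma_g))$ has a preimage in $\Aut(\pi_1(\Sigma_g))$, and one can ask whether this extension is linear. For certain convex cocompact free subgroups it is, because it is hyperbolic and cubulated \cite{Mj}. The extensions of lattice Veech groups, studied in \cite{DDLS}, are the fundamental groups of the universal families over Teichm\"uller curves. They contain fundamental groups of closed graph manifolds which carry no metric of non-positive curvature \cite{KL}, so cubulation is not available for them. The second question concerns the negatively curved compact K\"ahler manifolds of Mostow--Siu \cite{MS}, Zheng \cite{Zh} and Stover--Toledo \cite{ST}, whose universal covers are branched over the ball. We know of no earlier proof that one of them has a linear fundamental group.

In this paper we solve the first problem for the groups $G_k=\langle a,b\mid [a,b]^k\rangle$ and three related series, and we obtain positive examples for the two other questions. We do not decide whether $\Aut(\pi_1(\Sigma_g))$ is linear, and we treat neither all Veech groups nor all branched covers.

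The groups that we consider are commensurable with subgroups of orbifold fundamental groups $\Gamma_\alpha$ of the moduli space of five points on the sphere (Definition~\ref{defAdm}). For finitely many orbifold structures, Deligne and Mostow \cite{DM}, following Picard, showed that a simple hypergeometric integral identifies the universal cover with the ball. We use a double integral instead. Its monodromy is a specialization at roots of unity of the Lawrence--Krammer representation \cite{La,Kr1}, and it satisfies a Knizhnik--Zamolodchikov equation \cite{SV}. We show that its Hodge numbers are $(1,2,3)$ (Proposition~\ref{propHodge}) and that the Kodaira--Spencer map identifies the tangent space with the middle piece (Proposition~\ref{propKS}). Hence the period map is a spacelike immersion, of the largest possible dimension, in a complex pseudo-hyperbolic space. Section~\ref{secBoundary} shows that, under an integrality condition, it remains so along the orbifold locus and induces a complete metric. We then prove that such an immersion is injective (Lemma~\ref{lemSpacelike}).

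This last lemma is the complex analogue of the fact that a complete spacelike submanifold of maximal dimension in a real pseudo-hyperbolic space is an entire graph, see \cite{Me,LTW}. The idea of deducing discreteness of the monodromy from the invertibility of a Kodaira--Spencer map, by means of a flow, appears over curves in the work of Filip \cite{Fi}. Hodge structures on representations of this kind, and their use for uniformization or for orbifold K\"ahler groups, are studied in \cite{DeM,EF,Go}.

Our main results are the following:
\begin{itemize}\itemsep=0pt
\item[--] for every admissible weight $\alpha$, the group $\Gamma_\alpha$ is a discrete subgroup of $\mathrm{PU}(4,2)$ and is linear over $\Z$ (Theorem~\ref{thmMain}),
\item[--] for all $k\geq 2$, the group $\Aut(G_k)$ is linear over $\Z$ (Theorem~\ref{thmAut}), and so are the Veech extensions of uniformly ramified origamis, which exist in every genus (Theorem~\ref{thmVeech}),
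\item[--] there is a triple cover of a compact ball quotient, branched along a smooth totally geodesic curve, whose fundamental group is linear over $\Z$ (Theorem~\ref{thmBall}).
\end{itemize}

\textbf{Notations.} A group is \emph{linear over $\Z$} if it embeds in some $\mathrm{GL}_N(\Z)$. This property passes to subgroups and, by induction of representations, to overgroups of finite index. We write $z_{ij}=z_i-z_j$. If $\varphi$ is a real function on a complex manifold, $\partial\bar\partial\varphi$ denotes its Levi form, which we regard as a Hermitian form on tangent vectors. A Hermitian form has signature $(p,n)$ if it has $p$ positive and $n$ negative squares.

\section{Preliminaries}

\subsection{The moduli space of five points}\label{secModuli}

Let $\M$ be the moduli space of five distinct ordered points of $\PP^1$ and let $\Mb$ be its Deligne--Mumford compactification. The boundary consists of ten curves $D_{ij}$, along which $z_i=z_j$. Two of them meet, transversally and at one point, exactly when their pairs of indices are disjoint. We denote by $\gamma_{ij}\in\pi_1(\M)$ a meridian of $D_{ij}$.

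Putting $(z_1,\dots,z_5)=(s,0,1+t,1,\infty)$ identifies
\begin{equation}\label{eqW}
W=\big\{(s,t)\in\C^2 \mid z_{13}z_{14}z_{23}z_{24}\neq 0\big\}
\end{equation}
with an open subset of $\Mb$. In it, $\M=\{st\neq0\}$, $D_{12}=\{s=0\}$ and $D_{34}=\{t=0\}$. After a permutation of the five indices, any given boundary point lies in $W\cap\{s=0\}$.

\subsection{Twisted cohomology}\label{secTwisted}

Let $U$ be a smooth affine surface and let $\Psi$ be a multivalued function such that some power $\Psi^d$ is an invertible regular function on $U$. We denote by $H^*(U,\Psi)$ the cohomology of the complex of forms $\Psi\eta$, with $\eta$ regular. It is an eigenspace in the cohomology of a cyclic \'etale cover of $U$. We will use the following standard facts.

\begin{enumerate}\itemsep=2pt
\item[(H1)] (See \cite{De2,EV}.) Assume that $\Psi$ has non-trivial monodromy around each boundary component of a normal crossing compactification of $U$. Then $H^*(U,\Psi)$ coincides with its compactly supported version, is concentrated in degree $2$ and has dimension $\chi(U)$. It has a Hodge decomposition $H^{2,0}\oplus H^{1,1}\oplus H^{0,2}$. The space $H^{2,0}$ is that of the square-integrable $2$-forms $\Psi\eta$, and $H^{0,2}$ is conjugate to the corresponding space for $\Psi^{-1}$. The decomposition is orthogonal for the Hermitian form $h(v,w)=\int_U v\wedge\overline{w}$, which is positive definite on $H^{2,0}\oplus H^{0,2}$ and negative definite on $H^{1,1}$.

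\item[(H2)] (See \cite{Gr,Sc}.) In a family of such pairs with a simultaneous normal crossing compactification, the sum of $H^2(U,\Psi)$ and its Galois conjugates is a polarized integral variation of Hodge structure. In particular, the Hodge filtration satisfies $\nabla\mathcal{F}^2\subset\mathcal{F}^1$. If the monodromy is trivial around a normal crossing divisor of the base, the polarized variation extends across this divisor.

\item[(H3)] (See \cite{ESV,STV}.) Let $U$ be the complement of lines $\{l_r=0\}$ in $\C^2$ and let $\Psi=\prod_r l_r^{\epsilon_r}$. Give the exponent $-\sum_r\epsilon_r$ to the line at infinity. Assume that no exponent is an integer, and that at each point of $\PP^2$ lying on at least three lines the sum of the exponents is not an integer. Then $H^2(U,\Psi)$ is spanned by the forms $\Psi\, d\log l_r\wedge d\log l_{r'}$.
\end{enumerate}

\subsection{Logarithmic connections}\label{secLog}

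Let $\mathcal{E}$ be a holomorphic bundle on a polydisc with coordinates $(s,t)$. Let $\nabla$ be a flat connection on $\mathcal{E}$ with logarithmic poles along $st=0$, whose residues have their eigenvalues in $[0,1)$. By \cite[II.5]{De1}, near the origin there is a holomorphic trivialization of $\mathcal{E}$, with fiber $V$, in which
\[ \nabla=d+A\frac{ds}{s}+B\frac{dt}{t}, \]
where $A,B\in\End(V)$ are constant and commute. If there is no pole along $t=0$, then $B=0$. A section given by a holomorphic function $G$ in this trivialization is given by $s^At^BG$ in the flat, multivalued, trivialization.

Assume that $h$ is a flat non-degenerate Hermitian form. Then $e^{2\pi iA}$ is unitary for $h$, so it equals $e^{2\pi iA^*}$. Both $A$ and its adjoint $A^*$ have their eigenvalues in $[0,1)$, hence $A=A^*$. In the same way $B=B^*$, and therefore
\begin{equation}\label{eqNorm}
h\big(s^At^BG,s^At^BG\big)=h\big(|s|^{2A}|t|^{2B}G,G\big).
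\end{equation}

\section{The local system $\mathcal{V}_\alpha$}

\subsection{Definition and Hodge numbers}

Let $\alpha_1,\dots,\alpha_5$ be non-negative rational numbers such that $0<\sum_i\alpha_i<\frac12$. We set
\[ \mu_i=\tfrac12-\alpha_i,\qquad \nu=\tfrac12-\sum_{i=1}^5\alpha_i,\qquad e_{ij}=\alpha_i+\alpha_j=1-\mu_i-\mu_j. \]
It follows at once that
\begin{equation}\label{eqIneq}
\sum_{i=1}^5\mu_i=2+\nu,\qquad 0<\nu\leq\mu_i\leq\tfrac12,\qquad 0<2\mu_i-\nu<1,\qquad 0\leq e_{ij}<2e_{ij}+\nu<1.
\end{equation}

\begin{Definition}\label{defAdm}
The weight $\alpha$ is \emph{admissible} if, whenever $e_{ij}\neq0$, the number $k_{ij}=1/e_{ij}$ is an integer and $k_{ij}\nu$ is an integer. If $e_{ij}=0$ we call $D_{ij}$ a \emph{cusp}. We denote by $\Gamma_\alpha$ the quotient of $\pi_1(\M)$ by the normal subgroup generated by the elements $\gamma_{ij}^{k_{ij}}$ for which $e_{ij}\neq0$.
\end{Definition}

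From now on $\alpha$ is admissible. Let $z=(z_1,\dots,z_4)$ be distinct points of $\C$ and let $z_5=\infty$. Consider
\[ \Phi=(x-y)^{\nu}\prod_{i=1}^4\big((x-z_i)(y-z_i)\big)^{-\mu_i},\qquad \omega=\Phi\,dx\wedge dy. \]
Let $U_z$ be the space of unordered pairs of distinct points of $\C\setminus\{z_1,\dots,z_4\}$. In the coordinates $\xi_1=x+y$ and $\xi_2=xy$, it is the complement in $\PP^2$ of the conic $Q=(x-y)^2=0$ and of five tangent lines. These are the lines $\ell_i=(x-z_i)(y-z_i)=0$ for $i\leq4$, and the line at infinity. We have
\[ \omega=\Psi\,d\xi_1\wedge d\xi_2,\qquad \Psi=Q^{-\beta}\prod_{i=1}^4\ell_i^{-\mu_i},\qquad \beta=\frac{1-\nu}{2}. \]
Since $2\beta+\sum_{i=1}^5\mu_i=3$, the form $\omega$ has exponent $-\mu_5$ along the line at infinity.

\begin{Definition}
$\mathcal{V}_\alpha$ is the flat bundle with fibers $H^2(U_z,\Psi)$, and $\Omega$ is its section $[\omega]$.
\end{Definition}

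\begin{Proposition}\label{propHodge}
The bundle $\mathcal{V}_\alpha$ has rank $6$ and Hodge numbers $\big(h^{2,0},h^{1,1},h^{0,2}\big)=(1,2,3)$. The line $H^{2,0}$ is spanned by $\Omega$. In particular, $h$ has signature $(4,2)$.
\end{Proposition}

\begin{proof}
We obtain a normal crossing compactification of $U_z$ by blowing up each of the five points of tangency twice. Modulo $\Z$, the exponents of $\Psi^{-1}$ along the boundary components are $\beta$, $\mu_i$, $\mu_i+\beta$ and $2(\mu_i+\beta)$. By \eqref{eqIneq} we have $\frac12<\mu_i+\beta<1$, so none of them is an integer and (H1) applies. The five-punctured sphere has Euler characteristic $-3$, hence $\chi(U_z)=(-3)(-4)/2=6$.

For $p,q<1$, the function $|v|^{-2p}|v-u^2|^{-2q}$ is integrable near the origin of $\C^2$ if $p+q<\frac32$. Let $\varphi$ be regular on $U_z$. If $\varphi\omega$ is square-integrable, then $\varphi$ has no pole along the conic or the five lines, so it is constant. Conversely $\omega$ is square-integrable, since $\mu_i+\beta<\frac32$. Thus $H^{2,0}=\C\Omega$.

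Next let $\omega'=Q^{\beta-1}\prod_{i\leq4}\ell_i^{\mu_i-1}d\xi_1\wedge d\xi_2$, which has exponent $\mu_5$ along the line at infinity. If $\varphi\omega'$ is square-integrable, then $\varphi$ is a polynomial of degree at most $1$ in $\xi_1,\xi_2$. The converse holds because $(1-\mu_i)+(1-\beta)<\frac32$. Hence $h^{0,2}=3$, and $h^{1,1}=6-1-3=2$.
\end{proof}

\subsection{Explicit description of the connection}

In this subsection the indices run from $1$ to $4$. Let $\varphi(x,y)$ be a regular function on the space of ordered pairs. We denote by $\langle\varphi\rangle\in H^2(U_z,\Psi)$ the class of $\frac12(\varphi(x,y)+\varphi(y,x))\omega$. Exact forms have class zero, and the Gauss--Manin derivative $\nabla_k$ with respect to $z_k$ is computed on the integrand. Thus
\begin{gather}
\Big\langle\partial_x\varphi+\Big(\frac{\nu}{x-y}-\sum_i\frac{\mu_i}{x-z_i}\Big)\varphi\Big\rangle=0,\label{eqIBP}\\
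\nabla_k\langle\varphi\rangle=\Big\langle\partial_{z_k}\varphi+\mu_k\Big(\frac1{x-z_k}+\frac1{y-z_k}\Big)\varphi\Big\rangle.\label{eqGM}
\end{gather}
We have $\Omega=\langle1\rangle$, and we define
\[ w_i=\Big\langle\frac1{x-z_i}\Big\rangle,\qquad w_{ij}=w_{ji}=\Big\langle\frac1{(x-z_i)(y-z_j)}\Big\rangle. \]

\begin{Lemma}\label{lemBasis}
The six classes $w_{ij}$ with $i<j$ form a basis of $H^2(U_z,\Psi)$, and
\begin{equation}\label{eqw}
w_j=\frac1{1-\mu_5}\sum_i\mu_iz_{ji}w_{ij},\qquad
\Omega=-\frac{1}{(1-\mu_5)(1-\mu_5+\nu/2)}\sum_{i<j}\mu_i\mu_jz_{ij}^2w_{ij}.
\end{equation}
\end{Lemma}

\begin{proof}
Symmetrization gives $\big\langle\frac1{(x-y)(y-z_j)}\big\rangle=\frac12w_{jj}$, $\big\langle\frac1{x-y}\big\rangle=0$ and $\big\langle\frac{x}{x-y}\big\rangle=\frac12\Omega$. We apply \eqref{eqIBP} to the functions $\frac1{y-z_j}$, $\frac{x-z_j}{y-z_j}$ and $x$. Since $\sum_{i\leq4}\mu_i=2+\nu-\mu_5$, we get
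\begin{equation}\label{eqRel}
\sum_i\mu_iw_{ij}=\frac{\nu}2w_{jj},\qquad (\mu_5-1)w_j=\sum_i\mu_iz_{ij}w_{ij},\qquad \Big(\mu_5-1-\frac\nu2\Big)\Omega=\sum_i\mu_iz_iw_i.
\end{equation}
The last two relations give \eqref{eqw}.

The space of ordered pairs is the complement of a line arrangement. The exponents of $\Phi$ along the lines are $-\mu_i$, $\nu$ and, at infinity, $4+\nu-2\mu_5$. Their sums are $\nu-2\mu_i$ at the points $(z_i,z_i)$, and $2-\mu_5$ at the two multiple points at infinity. By \eqref{eqIneq}, none of these numbers is an integer. So (H3) applies, and after symmetrization it shows that the $w_{ij}$ with $i\leq j$ span $H^2(U_z,\Psi)$. Since $2\mu_j\neq\nu$, the first relation in \eqref{eqRel} eliminates the $w_{jj}$. The dimension is $6$, so the remaining classes form a basis.
\end{proof}

By \eqref{eqGM} and partial fractions, we have for $k\notin\{i,j\}$ (where $i=j$ is allowed)
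\begin{equation}\label{eqDer}
\nabla_k\Omega=2\mu_kw_k,\quad
\nabla_kw_j=\mu_k\Big(\frac{w_k-w_j}{z_{kj}}+w_{jk}\Big),\quad
\nabla_kw_{ij}=\mu_k\Big(\frac{w_{kj}-w_{ij}}{z_{ki}}+\frac{w_{ik}-w_{ij}}{z_{kj}}\Big).
\end{equation}

\begin{Lemma}\label{lemKZ}
In the basis $(w_{ij})_{i<j}$ we have $\nabla=d+\sum_{i<j}R_{ij}\,d\log z_{ij}$. The constant operators $R_{ij}=R_{ji}$ are given, for $\{i,j,m,m'\}=\{1,2,3,4\}$, by
\begin{gather*}
R_{ij}w_{mm'}=0,\qquad R_{ij}w_{im}=\mu_j(w_{jm}-w_{im}),\\
R_{ij}w_{ij}=(\nu-2\mu_i-2\mu_j)w_{ij}-\mu_m(w_{im}+w_{jm})-\mu_{m'}(w_{im'}+w_{jm'}).
\end{gather*}
\end{Lemma}

\begin{proof}
For $\nabla_kw_{ij}$ with $k\notin\{i,j\}$, this is \eqref{eqDer}. It remains to compute $\nabla_iw_{ij}$. We write the first relation of \eqref{eqRel} as $\mu_iw_{ij}=-(\mu_j-\nu/2)w_{jj}-\sum_{m\neq i,j}\mu_mw_{jm}$. Applying $\nabla_i$ and \eqref{eqDer}, we find
\[ \nabla_iw_{ij}=-\frac{(2\mu_j-\nu)(w_{ij}-w_{jj})+\sum_{m\neq i,j}\mu_m(w_{im}-w_{jm})}{z_{ij}}+\sum_{m\neq i,j}\mu_m\frac{w_{jm}-w_{ij}}{z_{im}}. \]
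After eliminating $w_{jj}$ with the same relation, this is $\sum_{k\neq i}R_{ik}w_{ij}/z_{ik}$.
\end{proof}

\subsection{The period map}

Let $V$ be the space of multivalued flat sections of $\mathcal{V}_\alpha$ over $\M\subset W$. Then $\Omega$ is a multivalued holomorphic function with values in $V$. It defines a map $P=[\Omega]$ from the universal cover of $\M$ to $\PP(V)$, which is equivariant for the projective monodromy
\[ \rho\colon\ \pi_1(\M)\to\mathrm{PU}(V,h)\cong\mathrm{PU}(4,2). \]
We set $\g=-\partial\bar\partial\log h(\Omega,\Omega)$.

\begin{Remark}\label{remSym}
The objects $P$, $\rho$ and $\g$ do not depend on which three points are normalized. Indeed, let $[\cdot,\cdot]$ be the determinant on $\C^2$. In homogeneous coordinates,
\[ \omega=[x,y]^\nu\prod_{i=1}^5\big([x,z_i][y,z_i]\big)^{-\mu_i}\,[x,dx]\wedge[y,dy]. \]
This expression is $\mathrm{SL}_2(\C)$-invariant and has degree $0$ in $x$ and in $y$. A change of normalization therefore multiplies all the periods by the same nowhere vanishing holomorphic function of $z$. So we may permute the five indices, together with the $\alpha_i$, when we study a boundary point.
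\end{Remark}

\begin{Proposition}\label{propKS}
The section $\Omega$ and its first derivatives span $\mathcal{F}^1=H^{2,0}\oplus H^{1,1}$. The form $\g$ is positive definite on $\M$.
\end{Proposition}

\begin{proof}
By \eqref{eqw}, the coefficient of $w_{ij}$ in $\sum_kc_k\mu_kw_k$ is a non-zero multiple of $c_i-c_j$. So the four vectors $\nabla_k\Omega=2\mu_kw_k$ span a space of dimension $3$. By (H2) and Proposition~\ref{propHodge}, this space is $\mathcal{F}^1$. Translations and dilations of $z$ only rescale $\Omega$. Hence $\xi\mapsto\nabla_\xi\Omega$ is an isomorphism from the tangent space of $\M$ onto $\mathcal{F}^1/\mathcal{F}^2$. Finally $\g(\xi,\xi)=-h(\eta,\eta)/h(\Omega,\Omega)$, where $\eta$ is the component of $\nabla_\xi\Omega$ in $H^{1,1}$, and $h$ is negative definite on $H^{1,1}$.
\end{proof}

\section{The period map near the boundary}\label{secBoundary}

By Remark~\ref{remSym}, it is enough to work near a point $p\in W$ at which $s=0$. We put $e=e_{12}$ and $f=e_{34}$. On $W$ we have $\nabla_s=\nabla_1$ and $\nabla_t=\nabla_3$. We call the point $s=t=0$ the \emph{corner}.

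\subsection{The logarithmic extension of $\mathcal{V}_\alpha$}

In the following formulas, $i$ runs over $\{1,2\}$ and $m$ over $\{3,4\}$. Define
\begin{gather*}
u_{00}=\sum_{i,m}\mu_i\mu_mw_{im},\qquad u_{10}=\sum_m\mu_m(w_{1m}-w_{2m}),\qquad u_{01}=\sum_i\mu_i(w_{i3}-w_{i4}),\\
u_{11}=w_{13}-w_{23}-w_{14}+w_{24},\qquad u_{20}=w_{12},\qquad u_{02}=w_{34}.
\end{gather*}
This is a constant change of basis. Let $\mathcal{E}$ be the extension of $\mathcal{V}_\alpha$ to $W$ which has the frame $v_{qr}=s^qt^ru_{qr}$.

\begin{Lemma}\label{lemLog}
The connection has logarithmic poles on $\mathcal{E}$. Its residue along $s=0$ preserves the subspaces $\mathcal{E}^q=\operatorname{span}(v_{q'r}\mid q'\geq q)$. It acts on the quotients $\mathcal{E}^0/\mathcal{E}^1$, $\mathcal{E}^1/\mathcal{E}^2$ and $\mathcal{E}^2$, of ranks $3$, $2$ and $1$, by the scalars $0$, $e$ and $2e+\nu$. The symmetric statement holds along $t=0$.
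\end{Lemma}

\begin{proof}
The entries of the connection matrix are rational functions, so it suffices to argue at a general point of each of the two divisors. By symmetry we consider $s=0$. Let $E_q$ be the span of the $u_{qr}$, that is,
\begin{gather*}
E_0=\operatorname{span}(\mu_1w_{13}+\mu_2w_{23},\ \mu_1w_{14}+\mu_2w_{24},\ w_{34}),\\
E_1=\operatorname{span}(w_{13}-w_{23},\ w_{14}-w_{24}),\qquad E_2=\C w_{12}.
\end{gather*}
We make three observations, using Lemma~\ref{lemKZ}.

First, $R_{12}$ is $0$ on $E_0$, is $e-1$ on $E_1$, and is $2e+\nu-2$ modulo $E_0+E_1$. These numbers are distinct, so $E_0$ and $E_1$ are eigenspaces of $R_{12}$. Second, $R_{34}$ and $R_{13}+R_{23}$ commute with $R_{12}$ because $\nabla$ is flat, so they preserve $E_0$ and $E_1$. Third, $R_{13}$ and $R_{14}$ map $E_0$ into $E_0+E_1$. Indeed, the coefficient of $w_{12}$ is $-\mu_2$ in $R_{13}w_{13}$, is $\mu_1$ in $R_{13}w_{23}$, and is $0$ in the images of $w_{14}$, $w_{24}$ and $w_{34}$. The case of $R_{14}$ is the same.

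Now
\[ s\nabla_s=s\partial_s+R_{12}+s\Big(\frac{R_{13}}{z_{13}}+\frac{R_{14}}{z_{14}}\Big),\qquad
\nabla_t=\partial_t+\frac{R_{34}}t+\frac{R_{13}+R_{23}}{z_{32}}+s\frac{R_{13}}{z_{31}z_{32}}. \]
When we replace $E_q$ by $s^qE_q$, the block from $E_q$ to $E_{q'}$ is multiplied by $s^{q-q'}$, and $q$ is added to the diagonal block of $s\nabla_s$. By the three observations, the blocks with $q'=q+1$ were divisible by $s$, and those with $q'=q+2$ were zero. So both operators are holomorphic in the new frame. The blocks with $q'<q$ now vanish at $s=0$, and the diagonal blocks of $s\nabla_s$ are $0$, $e$ and $2e+\nu$ there.
\end{proof}

\begin{Lemma}\label{lemFrame}
The sections $\Omega$, $s\nabla_s\Omega$, $t\nabla_t\Omega$, $st\nabla_s\nabla_t\Omega$, $v_{20}$, $v_{02}$ form a frame of $\mathcal{E}$ on $W$.
\end{Lemma}

\begin{proof}
The difference $z_{1m}^2-z_{2m}^2$ is divisible by $s$, and $z_{12}^2w_{12}=v_{20}$. So \eqref{eqw} shows that $\Omega$ has no pole along $s=0$ as a section of $\mathcal{E}$. The same holds along $t=0$. By Lemma~\ref{lemLog}, the six sections are therefore holomorphic.

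Let us compute their determinant in the basis $(w_{ij})$. We work modulo $w_{12}$ and $w_{34}$, and up to invertible functions on $W$. By \eqref{eqDer}, $\nabla_s\nabla_t\Omega$ equals $w_{13}$ modulo $\nabla_s\Omega$ and $\nabla_t\Omega$. By \eqref{eqw}, $\nabla_s\Omega$ and $\nabla_t\Omega$ equal $w_{14}$ and $w_{23}$ modulo $w_{13}$, and $\Omega$ equals $w_{24}$ modulo $w_{13},w_{14},w_{23}$. Hence the determinant of the six sections is $s^4t^4$ times an invertible function. This is also the determinant of $(v_{qr})$.
\end{proof}

By \eqref{eqIneq}, the eigenvalues of the residues lie in $[0,1)$. So Section~\ref{secLog} applies near $p$ and gives
\[ \Omega=s^At^BG(s,t), \]
where $G$ is holomorphic, and $B=0$ unless $p$ is the corner. The eigenvalue $2e+\nu$ of $A$ is simple, with eigenvector $v_{20}(p)$. At the corner, the eigenvalue $2f+\nu$ of $B$ is simple, with eigenvector $v_{02}(p)$. We call these one or two eigenlines \emph{exceptional}. They are stable under $A$ and $B$, and their sum has a unique stable complement $V^\flat$. Let $G^\flat$ be the projection of $G$ to $V^\flat$. Lemma~\ref{lemFrame} says that, at $p$,
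\begin{equation}\label{eqIndep}
\begin{cases}
G^\flat,\ AG^\flat,\ \partial_tG^\flat,\ A\partial_tG^\flat\ \text{ are linearly independent,} & \text{if $p$ is not the corner,}\\
G^\flat,\ AG^\flat,\ BG^\flat,\ ABG^\flat\ \text{ form a basis of $V^\flat$,} & \text{if $p$ is the corner.}
\end{cases}
\end{equation}

If $e\neq0$, we introduce a coordinate $\sigma$ by $s=\sigma^{k_{12}}$. If $p$ is the corner and $f\neq0$, we introduce $\tau$ by $t=\tau^{k_{34}}$. If $p$ is not the corner, we set $\tau=t-t(p)$. We call these the \emph{orbifold coordinates} at $p$. Note that $k_{ij}\geq3$, since $e_{ij}<\frac12$.

\subsection{Divisors of finite order}

\begin{Proposition}\label{propCone}
Assume that $p$ lies on no cusp. Then, near the origin of the orbifold coordinates, $\Omega$ is single-valued and holomorphic, $h(\Omega,\Omega)>0$, the map $P$ is an immersion, and $\g$ is positive definite.
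\end{Proposition}

\begin{proof}
The scalars in Lemma~\ref{lemLog} are distinct, so $A$ is diagonalizable. The eigenvalues of $k_{12}A$ are $0$, $1$ and $2+k_{12}\nu$, and they are integers because $\alpha$ is admissible. The same is true of $k_{34}B$ at the corner. Hence $\Omega$ is a holomorphic function of $(\sigma,\tau)$.

Suppose that $p$ is not the corner, and let $G_0$ and $G_e$ be the components of $G$ for the eigenvalues $0$ and $e$ of $A$. At the origin, $\Omega$, $\partial_\sigma\Omega$ and $\partial_\tau\Omega$ are equal to $G_0$, $G_e$ and $\partial_tG_0$. The four vectors in \eqref{eqIndep} have the same span as $G_0,G_e,\partial_tG_0,\partial_tG_e$, so the latter are independent. At the corner, $\Omega$, $\partial_\sigma\Omega$ and $\partial_\tau\Omega$ are the components of $G$ for the joint eigenvalues $(0,0)$, $(e,0)$ and $(0,f)$ of $(A,B)$. They are independent by \eqref{eqIndep} for the same reason. So $P$ is an immersion in both cases.

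By (H2), the polarized Hodge filtration extends to the origin. By continuity and Proposition~\ref{propKS}, $\mathcal{F}^2$ is still spanned by $\Omega$, and $\mathcal{F}^1$ by the independent vectors $\Omega,\partial_\sigma\Omega,\partial_\tau\Omega$. The assertions about signs follow as in Proposition~\ref{propKS}.
\end{proof}

\subsection{Cusps}

Put $\lambda_s=-\log|s|^2$ and $\lambda_t=-\log|t|^2$. The Poincar\'e metric of the punctured disc is
\[ \g_s=-\partial\bar\partial\log\lambda_s=\frac{|ds|^2}{|s|^2\lambda_s^2}, \]
and we define $\g_t$ in the same way. Assume that $e=0$. We set $\g_0=\g_s+\g_t$ if $p$ is the corner and $f=0$, and $\g_0=\g_s+|d\tau|^2$ otherwise.

\begin{Proposition}\label{propCusp}
There is a constant $c>0$ such that $\g\geq c\,\g_0$ near $p$.
\end{Proposition}

\begin{proof}
Call a function \emph{negligible} if it is a finite sum of smooth functions multiplied by non-constant monomials in $s$, $\bar s$, $|s|^{2\nu}$, $1/\lambda_s$. When $p$ lies on two cusps, we also allow the corresponding variables in $t$. If $\varepsilon$ is negligible, then $\varepsilon$ and the $\g_0$-norms of $d\varepsilon$ and $\partial\bar\partial\varepsilon$ tend to $0$ at $p$. This follows from $s\partial_s\lambda_s=-1$ and from the fact that positive powers of $|s|$ decay faster than all powers of $1/\lambda_s$. Consequently $\partial\bar\partial\log(1+\varepsilon)=o(\g_0)$.

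Let $N$ be the nilpotent part of $A$. It is self-adjoint, it coincides with $A$ on $V^\flat$ and it vanishes on the exceptional lines. By Lemma~\ref{lemLog}, $N^2=0$ and $N$ has rank at most $2$.

1) Suppose that $p$ lies on only one cusp. Then $H=t^BG$ is a holomorphic function of $(s,\tau)$. The vectors $NH$ and $N\partial_\tau H$ are independent at the origin. Indeed, they are $AG^\flat$ and $A\partial_tG^\flat$ if $p$ is not the corner, and they have the same span as $AG^\flat$ and $ABG^\flat$ if it is. So the classes of $H$ and $\partial_\tau H$ form a basis of $V/\ker N$. On this space the Hermitian form $h'(v,w)=-h(Nv,w)$ is non-degenerate.

Let $\phi(\tau)=h'(H(0,\tau),H(0,\tau))$. By \eqref{eqNorm},
\begin{equation}\label{eqExp}
h(\Omega,\Omega)=\lambda_s\,h'(H,H)+\psi_1+|s|^{2\nu}\psi_2
\end{equation}
with $\psi_1,\psi_2$ smooth. On the other hand, $h(\Omega,\Omega)$ is a constant multiple of $\int_{\C^2}|\Phi|^2$. At $p$ the integrand has the non-integrable factor $|x|^{-2(\mu_1+\mu_2)}=|x|^{-2}$. By Fatou's lemma, $h(\Omega,\Omega)$ tends to $+\infty$ at $p$. By continuity this remains true along $\tau=0$, where \eqref{eqExp} reads $\lambda_s\phi(0)+O(1)$. Hence $\phi(0)>0$.

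We can now write $h(\Omega,\Omega)=\lambda_s\phi(\tau)(1+\varepsilon)$ with $\varepsilon$ negligible. It follows that
\[ \g=\g_s+\delta\,|d\tau|^2+o(\g_0),\qquad \delta=-\partial_\tau\partial_{\bar\tau}\log\phi\,(0). \]
The number $-\delta\phi(0)^2$ is the Gram determinant of $h'$ in the basis $(H,\partial_\tau H)$, so $\delta\neq0$. Since $\g$ is positive, $\delta>0$.

2) Suppose that $p$ lies on two cusps. On $V^\flat$ we have $A^2=B^2=0$. The two exceptional lines have joint eigenvalues $(\nu,0)$ and $(0,\nu)$. By \eqref{eqNorm},
\[ h(\Omega,\Omega)=\lambda_s\lambda_t(c_0+\varepsilon),\qquad c_0=h\big(ABG^\flat,G^\flat\big)(p), \]
with $\varepsilon$ negligible. At $p$, the non-zero vector $ABG^\flat$ is orthogonal to the exceptional lines and to $AG^\flat$, $BG^\flat$ and $ABG^\flat$. Since $h$ is non-degenerate, \eqref{eqIndep} forces $c_0\neq0$. Thus $\g=\g_s+\g_t+o(\g_0)$.
\end{proof}

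\section{Faithful projective representation of $\Gamma_\alpha$}

\subsection{Complete spacelike immersions}

\begin{Lemma}\label{lemSpacelike}
Let $(V,h)$ be a Hermitian space of signature $(r,n)$ and let $X$ be a connected complex manifold of dimension $n$. Let $P\colon X\to\PP(V)$ be a holomorphic map whose local lifts $v$ satisfy $h(v,v)>0$. Assume that $\g=-\partial\bar\partial\log h(v,v)$ is positive definite and complete. Then $P$ is injective and $X$ is contractible. Moreover, $P$ is proper as a map to the space of positive lines.
\end{Lemma}

\begin{proof}
Fix $x_0\in X$. Choose an orthogonal decomposition $V=V_+\oplus V_-$ into a positive definite and a negative definite subspace, such that $P(x_0)\subset V_+$. Write $h(v,v)=|v_+|^2-|v_-|^2$, and consider the smooth function
\[ u=\frac{|v_-|^2}{h(v,v)}\geq0 \]
on $X$.

Let $x\in X$ and choose $v\in P(x)$ with $h(v,v)=1$. The differential of $P$ identifies $T_xX$ with a subspace $T$ of $v^\perp$, in such a way that $\g=-h|_T$. So $T$ is negative definite of dimension $n$, and the projection $T\to V_-$ is an isomorphism. If $u(x)=0$, it follows that the $V_-$-component of a local lift of $P$ is a local biholomorphism at $x$. Hence $u^{-1}(0)$ is discrete.

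Let $Z_x\in T$ be the vector whose projection to $V_-$ is $-v_-$. As a tangent vector it does not depend on the choice of $v$, so $Z$ is a smooth vector field on $X$. It satisfies
\[ du(Z)=-2u,\qquad \g(Z,Z)\leq|v_-|^2=u. \]
Thus the trajectory of $Z$ issued from $x$ has $u=u(x)e^{-2\theta}$ at time $\theta$, and its speed is at most $\sqrt{u(x)}\,e^{-\theta}$. Since $\g$ is complete, it is defined for all $\theta\geq0$. It converges, locally uniformly in $x$, to a point of $u^{-1}(0)$ at distance at most $\sqrt{u(x)}$ from $x$.

The flow is therefore a deformation retraction of the connected space $X$ onto the discrete set $u^{-1}(0)$. So $u^{-1}(0)=\{x_0\}$ and $X$ is contractible. If $P(x)=P(x_0)$, then $u(x)=0$ and $x=x_0$. As $x_0$ was arbitrary, $P$ is injective. Finally, $u$ is bounded on the preimage of a compact set of positive lines. This preimage is then closed and bounded, hence compact.
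\end{proof}

\subsection{The main theorem}

\begin{Theorem}\label{thmMain}
Let $\alpha$ be an admissible weight. Then $\rho$ induces a faithful representation $\Gamma_\alpha\to\mathrm{PU}(4,2)$ with discrete image. Moreover, $\Gamma_\alpha$ is linear over $\Z$.
\end{Theorem}

\begin{proof}
We saw in the proof of Proposition~\ref{propCone} that $e^{2\pi ik_{12}A}=1$ when $e_{12}\neq0$. So $\rho$ factors through $\Gamma_\alpha$. Let $X^\circ\to\M$ be the connected Galois cover with group $\Gamma_\alpha$. The map $P$ is defined on $X^\circ$.

Let $p$ be a boundary point lying on no cusp, and let $\Delta$ be a small polydisc around $p$. The group $\pi_1(\Delta\cap\M)$ acts on the orbifold coordinates by rotations, through a finite group $\Z/k_{12}$ or $\Z/k_{12}\times\Z/k_{34}$. This finite group maps to $\Gamma_\alpha$. It even injects into $\mathrm{PU}(4,2)$, because $P$ is equivariant and is injective near the origin by Proposition~\ref{propCone}. Hence each component of the preimage of $\Delta\cap\M$ in $X^\circ$ is the cover defined by the orbifold coordinates. Filling in these charts, we obtain a connected complex surface $X\supset X^\circ$. The group $\Gamma_\alpha$ acts on $X$ faithfully and properly discontinuously, and the quotient is the complement of the cusps in $\Mb$. By Propositions~\ref{propKS} and~\ref{propCone}, $P$ extends to $X$, takes its values in positive lines, and $\g$ is positive definite on $X$.

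Let us show that $\g$ is complete. By Propositions~\ref{propKS}, \ref{propCone} and~\ref{propCusp} and by compactness, $\g$ dominates a smooth metric on $\Mb$. So a path of finite length in $X$ projects to a path which converges to some $p\in\Mb$. If $p$ were on a cusp, $\log\lambda_s$ would tend to infinity along the path, whereas it has finite variation by Proposition~\ref{propCusp}. So $p$ lies on no cusp. The path then ends in a single chart of $X$ over a neighbourhood of $p$, where it converges.

We can now apply Lemma~\ref{lemSpacelike} with $(r,n)=(4,2)$. If $\rho(\gamma)=1$, then $P\circ\gamma=P$, so $\gamma$ acts trivially on $X$ and $\gamma=1$. The image of $\rho$ is discrete because $P$ is proper and the action on $X$ is properly discontinuous.

Finally, $V$ is an eigenspace in the cohomology of a family of cyclic covers. So the linear monodromy preserves a finitely generated $\Z[\zeta]$-module $L$ with $L\otimes_{\Z[\zeta]}\C=V$, where $\zeta$ is a root of unity. The projective monodromy acts faithfully by conjugation on $\End_{\Z[\zeta]}(L)$, which is a free abelian group of finite rank.
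\end{proof}

\section{Applications}

\subsection{Automorphism groups of Fuchsian groups}

We use two classical facts on a cocompact Fuchsian group $\Lambda$. First, $\Out(\Lambda)$ is the group of isotopy classes of homeomorphisms of the quotient surface which preserve the cone points and their orders \cite{Zi,MH}. Second, subgroups of finite index in $\Lambda$ have trivial centralizer. It follows that an automorphism which is the identity on a normal subgroup of finite index is the identity.

\begin{Theorem}\label{thmAut}
Let $k\geq2$ and let $\Lambda$ be a Fuchsian group of signature
\[ (1;k),\qquad (0;2,2,2,2k),\qquad (0;2,2,2k,2k)\qquad\text{or}\qquad (0;2k,2k,2k,2k). \]
Then $\Aut(\Lambda)$ is linear over $\Z$. In particular this holds for $G_k=\langle a,b\mid[a,b]^k\rangle$.
\end{Theorem}

\begin{proof}
Take $\alpha=\big(0,0,0,0,\frac1{2k}\big)$. The six divisors $D_{ij}$ with $i,j\leq4$ are cusps. For the others, $k_{i5}=2k$ and $k_{i5}\nu=k-1$. So $\alpha$ is admissible.

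Forgetting the fifth point is a fibration $\M\to M_{0,4}$. Its fiber is a four-punctured sphere, whose peripheral loops are the $\gamma_{i5}$. The group $\pi_1(\M)$ preserves the conjugacy class of each of them in the fundamental group of the fiber. So we have an exact sequence
\[ 1\to\Lambda_k\to\Gamma_\alpha\to\pi_1(M_{0,4})\to1, \]
where $\Lambda_k$ has signature $(0;2k,2k,2k,2k)$. Consider the morphism $\Gamma_\alpha\to\Aut(\Lambda_k)$ given by conjugation. It maps $\Lambda_k$ isomorphically onto the inner automorphisms. It induces the inclusion in $\Out(\Lambda_k)$ of the pure mapping class group $\pi_1(M_{0,4})$, which has finite index. Hence $\Gamma_\alpha$ is a subgroup of finite index in $\Aut(\Lambda_k)$, and the latter is linear over $\Z$ by Theorem~\ref{thmMain}.

Let $\Lambda$ have signature $(0;2,2,2,2k)$ or $(0;2,2,2k,2k)$. Its elements of order $2k$ generate a characteristic subgroup, with quotient $(\Z/2)^2$ or $\Z/2$ respectively. This subgroup has signature $(0;2k,2k,2k,2k)$. So $\Aut(\Lambda)$ embeds in $\Aut(\Lambda_k)$ by restriction.

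It remains to treat $G_k$, which has signature $(1;k)$. We have $\Out(G_k)=\mathrm{GL}_2(\Z)$. The preimage $\Lambda$ of $\{\pm1\}$ in $\Aut(G_k)$ is the orbifold group of the quotient of the torus by the elliptic involution, so it has signature $(0;2,2,2,2k)$. It is normal in $\Aut(G_k)$, and its centralizer is trivial because it contains the inner automorphisms. Thus $\Aut(G_k)$ embeds in $\Aut(\Lambda)$.
\end{proof}

\subsection{Extensions of Veech groups}

An \emph{origami} is a connected finite cover $S\to\mathbb{R}^2/\Z^2$ branched only over $0$. We call it \emph{uniformly ramified} if all the points above $0$ have the same ramification index $k\geq2$. This is the case for every Galois origami of genus at least $2$. There are examples in every genus $g\geq2$. Indeed, the permutations $i\mapsto i+1$ and $i\mapsto-i$ of $\Z/(2g-1)$ have a $(2g-1)$-cycle as commutator. So they define a totally ramified origami, which has genus $g$ by the Riemann--Hurwitz formula.

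Let $\Aff(S)$ be the group of orientation-preserving affine automorphisms of $S$. Its image in $\mathrm{SL}_2(\mathbb{R})$ is the Veech group of $S$, and it is a lattice. The \emph{Veech extension} $\Gamma_S$ is the group of all lifts of elements of $\Aff(S)$ to the universal cover $\widetilde S$. It fits into an exact sequence
\[ 1\to\pi_1(S)\to\Gamma_S\to\Aff(S)\to1. \]

\begin{Theorem}\label{thmVeech}
If $S$ is a uniformly ramified origami, then $\Gamma_S$ is linear over $\Z$.
\end{Theorem}

\begin{proof}
The surface $\widetilde S$ is the universal cover of the torus with a cone point of order $k$, with deck group $G_k$. Its singular points are exactly the points sent to $\Z^2$ by the developing map. So an affine automorphism of $\widetilde S$ with trivial derivative covers an integral translation, and it belongs to $G_k$. Thus $G_k$ is the kernel of the derivative on $\Aff\big(\widetilde S\big)$. An element of $\Aff\big(\widetilde S\big)$ which centralizes $G_k$ has a derivative which fixes $\Z^2$ pointwise. It therefore lies in the center of $G_k$, which is trivial. Hence $\Gamma_S\subset\Aff\big(\widetilde S\big)$ embeds in $\Aut(G_k)$, and Theorem~\ref{thmAut} applies.
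\end{proof}

\subsection{A branched cover of a ball quotient}

\begin{Theorem}\label{thmBall}
There exist a compact complex hyperbolic surface $Y_0$, a non-empty smooth totally geodesic curve $D\subset Y_0$ and a cyclic triple cover $Y\to Y_0$ branched exactly along $D$, such that $\pi_1(Y)$ is a discrete subgroup of $\mathrm{PU}(4,2)$ and is linear over $\Z$.
\end{Theorem}

\begin{proof}
Take $\alpha=\big(\frac1{12},\frac1{12},\frac1{12},\frac1{12},0\big)$. Then $\nu=\frac16$, $k_{ij}=6$ for $i,j\leq4$, and $k_{i5}=12$. So $\alpha$ is admissible and there are no cusps.

We apply the theorem of Deligne and Mostow \cite{DM} to the weights $\frac1{12}(5,5,5,5,4)$. It states that $\Mb$, with order $6$ along the $D_{ij}$ for $i,j\leq4$ and order $4$ along the $D_{i5}$, is the quotient of the ball by a cocompact lattice. Let $Y_0$ be the quotient of the ball by a torsion-free subgroup of finite index. Let $D\subset Y_0$ be the preimage of the four disjoint curves $D_{i5}$. It is locally the mirror of a single complex reflection, so it is smooth and totally geodesic.

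The rational function $\varphi=z_{12}/z_{34}$ on $\Mb$ has divisor
\[ D_{12}-D_{34}+D_{35}+D_{45}-D_{15}-D_{25}. \]
On $Y_0$ it therefore has order $\pm4$ along each component of $D$, and order $0$ or $\pm6$ along every other curve. Let $Y$ be the normalization of $Y_0$ in the extension generated by $\varphi^{1/3}$. It is a smooth cyclic triple cover, totally ramified along $D$ and unramified elsewhere.

The map $Y\to\Mb$ is an orbifold covering for the orders $6$ and $12$. So $Y$ is the quotient of the surface $X$ in the proof of Theorem~\ref{thmMain} by a subgroup of $\Gamma_\alpha$ which acts freely. By Lemma~\ref{lemSpacelike}, $X$ is contractible. Hence this subgroup is $\pi_1(Y)$, and we conclude by Theorem~\ref{thmMain}.
\end{proof}

\begin{Remark}
By \cite{Zh,ST}, the surface $Y$ has a K\"ahler metric of negative sectional curvature and is not homotopy equivalent to a locally symmetric manifold. By Theorem~\ref{thmBall}, its fundamental group is residually finite.
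\end{Remark}

\subsection{A question about the other signatures}

Let $\alpha=\big(0,0,0,0,\frac1l\big)$ with $l\geq3$ odd. The local exponents along $D_{i5}$ are $0$, $\frac1l$ and $\frac12+\frac1l$, so the local monodromy has order $2l$. The period map is then ramified in the orbifold coordinate, and Lemma~\ref{lemSpacelike} does not apply. Our argument thus leaves the following question open.

\begin{Question}
Is $\Aut(\Lambda)$ linear for every Fuchsian group $\Lambda$ of signature $(0;l_1,l_2,l_3,l_4)$?
\end{Question}

\end{document}
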